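\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\reals}{\mathbb R}

\begin{document}

\title{Approximate shortest paths on polyhedral surfaces in near-linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given $\epsilon>0$ and two points of a polyhedral surface with $n$ triangles, we join them by a path that is at most $1+\epsilon$ times as long as the shortest one, in deterministic time $O(\epsilon^{-3}n\log^4(n/\epsilon))$. The surface need not be convex, and the constant does not depend on the shapes of its triangles.
\end{abstract}

\section{Introduction}

A shortest path on a polyhedral surface is easy to find once we know which triangles it crosses: lay them out in the plane and pull the path tight. The difficulty is to choose the triangles, and the standard algorithms for doing so take quadratic time. We will show that nearly linear time is enough if a small relative error is allowed, however long and thin the triangles are.

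\begin{thm}\label{main}
Let $S\subset\reals^3$ be a polyhedral surface with $n$ triangles, let $s,t\in S$, and let $0<\epsilon<1$. A polygonal path in $S$ from $s$ to $t$ of length at most $(1+\epsilon)\,d(s,t)$ can be computed deterministically in time $O(\epsilon^{-3}n\log^4(n/\epsilon))$. The implied constant is absolute.
\end{thm}

Here a polyhedral surface is a connected union of $n\ge2$ nondegenerate triangles, any two of which meet in a common edge, in a common vertex, or not at all, with no edge in more than two triangles. It may have boundary and any genus. We write $d$ for its path metric. One step of computation is an exact arithmetic operation, comparison or square root.

Mitchell, Mount and Papadimitriou \cite{MMP} compute $d(s,t)$ exactly in time $O(n^2\log n)$, and Chen and Han \cite{CH} in time $O(n^2)$. Near-linear algorithms are known for convex surfaces, both approximate \cite{AHSV} and exact \cite{SS}, and for certain classes of well-shaped surfaces \cite{Schreiber}. The approximation scheme of Aleksandrov, Maheshwari and Sack \cite{AMS} is near-linear in $n$, but its constant grows like the reciprocals of the angles of the triangles. Recent methods for replacing a bad triangulation by a better intrinsic one \cite{Dubois,Portalgons} apply to more general surfaces than ours, but their time bounds are at least quadratic.

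For arbitrary non-convex surfaces, the best subquadratic results I know are those of Varadarajan and Agarwal \cite{VA}. They obtain the ratio $7(1+\epsilon)$ in time $O(n^{5/3}\log^{5/3}n)$ and the ratio $15(1+\epsilon)$ in time $O(n^{8/5}\log^{8/5}n)$. This left open whether the ratio $1+\epsilon$ is possible in subquadratic time, and whether any constant ratio is possible in near-linear time. Theorem \ref{main} answers both questions. Kapoor \cite{Kapoor} announced an exact $O(n\log^2n)$ algorithm in 1999, but to my knowledge a complete proof has not appeared; see the discussion in \cite{SS}. We make no claim about the exact problem.

Theorem \ref{main} will be deduced from a statement about all pairs of vertices at once. Let $D$ be the greatest length of an edge, let $h$ be the least altitude of a triangle, and put $\Phi=D/h$.

\begin{thm}\label{spanner}
Let $S$ be a polyhedral surface with $n$ triangles in a Euclidean space of any dimension, and let $0<\epsilon<1$. Put $J=\log(n\Phi/\epsilon)$. From the incidences and edge lengths of $S$ we can compute, in time $O(\epsilon^{-3}nJ^2\log^2n)$, a weighted graph $G$ of size $O(\epsilon^{-3}nJ\log^2n)$ whose nodes include the vertices of $S$, and such that
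$$ d(u,w)\le d_G(u,w)\le(1+\epsilon)\,d(u,w) $$
for all vertices $u,w$.
\end{thm}

In particular, within the same time bound we can approximate the distances from one vertex to all the others. If $S\subset\reals^3$ has $b$-bit integer coordinates, then $\log\Phi=O(b)$.

One ingredient of the proof comes from Bishop's linear time algorithm for conformal mapping \cite{Bishop}. He separates a polygon into thick and thin parts. The thick parts are covered by Whitney boxes whose number is proportional to the number of vertices. The thin parts are never subdivided, because explicit formulas describe them. He also transports boundary points by flowing along circular arcs orthogonal to the sides of crescents, and shares the compositions of the resulting maps among all the points. We adapt his covering to the edges of a surface, and combine it with a flow that resembles his.

The first idea is the flow. Near each corner of a triangle we join points of the two sides that are equally far from the corner. These segments, called rungs, fit together into curves that we call leaves. Moving along the leaves carries pieces of edges isometrically to other edges. A stack of thin triangles is crossed by a family of parallel leaves, and a single rigid motion describes how the whole stack unfolds. The same leaves, drawn with circular arcs, appear in Bishop's work on nonobtuse triangulation \cite{BishopNOT}.

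The second idea is a Whitney-type covering. The flow is singular at only $O(n)$ points, called marks. At distance $R$ from the marks we place nodes about $\epsilon R$ apart. This takes $O(n/\epsilon^2)$ nodes per scale, because we put none on most of the edges in a thin stack. The usual Steiner point methods, such as \cite{AMS}, put nodes on every edge that a path crosses.

The remaining problem is speed, since a very short leaf may cross a fixed fraction of all the edges. In \cite{Bishop} the maps to be composed are arranged in a tree, and on a surface they are not. Instead we use the fact that the first return map of the flow to \emph{any} set of edges has only $O(n)$ discontinuities. We compute these maps for a decreasing sequence of sets and use them like the levels of a skip list \cite{Pugh}. The sets are hitting sets, in the spirit of \cite{UY}. Compressed tracing of curves through a triangulation was studied earlier in \cite{AHT,EN}. We need only leaves that cross no edge twice, and this is what makes a near-linear bound possible here.

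\section{Summary of the proof}

The graph of Theorem \ref{spanner} is built as follows.
\begin{enumerate}
\item Compute the first return maps (Lemma \ref{levels}).
\item At each scale, start leaves near the marks and place stations along them (Lemma \ref{stations}).
\item In each triangle, join the marks and stations on its boundary by a planar spanner.
\item Join each station to a few distant edges on its leaf. Two nearby stations will always have such an edge in common (Lemma \ref{short}).
\end{enumerate}
The remaining sections are:
\begin{description}
\item[Section \ref{s-leaves}] We define rungs, leaves and marks.
\item[Section \ref{s-shadow}] We compare leaves with shortest paths.
\item[Section \ref{s-fast}] We show how to follow a leaf in polylogarithmic time.
\item[Section \ref{s-stations}] We place the stations.
\item[Section \ref{s-links}] We define $G$ and estimate short distances in it.
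\item[Section \ref{s-proof}] We prove Theorem \ref{spanner}.
\item[Section \ref{s-path}] We turn a path in $G$ into an explicit path in $S$.
\item[Section \ref{s-geometry}] We remove the dependence on $\Phi$ and prove Theorem \ref{main}.
\end{description}

Besides Dijkstra's algorithm, we use two standard results. First, for $m$ points in the plane and $0<\eta<1$, one can compute in time $O(\eta^{-1}m\log m)$ a graph of $O(m/\eta)$ straight segments on these points in which all distances are at most $1+\eta$ times the Euclidean ones \cite{Clarkson,KG,NS}. Second, the shortest path between two points through a given chain of triangles, each glued to the next along an edge, can be computed in linear time \cite{LP,HS}.

\section{Rungs, leaves and marks}\label{s-leaves}

Until the last section, $S$ is as in Theorem \ref{spanner}. An \emph{edge point} is a point that lies on an edge of $S$.

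A segment contained in a triangle is the only shortest path between its ends, since this is true in the ambient space. Therefore a shortest path meets each triangle and each edge in a segment, a point, or the empty set. It consists of at most $n$ segments, and if it runs along an edge it can leave that edge only at a vertex. Distinct vertices are at distance at least $h$, because a path leaving the triangles around a vertex must reach the opposite side of one of them.

Let $T$ be a triangle with a corner $v$ of angle $\theta$. The inscribed circle of $T$ touches both sides through $v$ at the same distance $\tau_v$ from $v$. For $0<t<\tau_v$, the segment joining the points of these two sides at distance $t$ from $v$ is called a \emph{rung}. Its length is
$$\lambda(t)=2t\sin(\theta/2).$$
A side $vw$ of $T$ has length $\tau_v+\tau_w$. Hence each interior point of a side, other than the tangent point, is an end of exactly one rung in $T$.

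We need two elementary facts. If $p,p'$ lie on the two sides through $v$, at distances $a,b$ from $v$, then the law of cosines gives
\begin{equation}\label{cosine}
|p-p'|^2=(a-b)^2+\lambda(a)\lambda(b).
\end{equation}
Also, every point $z$ of the side $ww'$ opposite $v$ is within $\tau_w$ of $w$ or within $\tau_{w'}$ of $w'$, and so
\begin{equation}\label{opposite}
|z-v|\ge\tau_v .
\end{equation}

A \emph{dart} is an interior point of an edge together with one of the two sides of that edge. At a boundary edge, one of the sides has no triangle. Given a dart, follow its rung through the triangle on the chosen side, and at the other end choose the side facing away from this triangle. This defines a map $F$ on darts. It is undefined if there is no triangle on the chosen side, or if the point is the tangent point of that triangle. The map $F$ is injective, since a rung can be followed backwards.

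A \emph{leaf segment} is a sequence $y_0,\dots,y_k$ with $y_{i+1}=F(y_i)$. We use the same letters for darts and their points, and we identify a leaf segment with the path formed by its rungs. It is \emph{simple} if its points lie on distinct edges. The reverse of a leaf segment is again a leaf segment.

The \emph{marks} are the vertices of $S$ and the tangent points of all the inscribed circles. There are at most $6n$ marks, and at most four on each edge. Let $\rho(z)$ be the $d$-distance from $z$ to the nearest mark. This function is $1$-Lipschitz and at most $D$. The \emph{clearance} of an edge point is its distance to the nearest mark on its own edge. Clearance is at least $\rho$, and we have the following crude converse.

\begin{lemma}\label{own}
The clearance of an edge point $p$ is at most $\Phi\rho(p)$.
\end{lemma}

\begin{proof}
We may assume $p$ is not a mark. Take a shortest path from $p$ to a nearest mark. If it starts along the edge $e$ of $p$, it ends at a mark on $e$. Otherwise its first segment crosses a triangle from $e$ to a second side. Let $v$ be the common vertex of the two sides and $\theta$ the angle there. Since $\sin\theta\ge h/D$, the segment has length at least $|p-v|\sin\theta\ge|p-v|/\Phi$.
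\end{proof}

Suppose $y_0,\dots,y_{k-1}$ have clearance at least $c$. Then each rung of $y_0,\dots,y_k$ has $c\le t\le\tau_v-c$. If we slide any one of the points along its edge by a distance $u<c$, we therefore get a \emph{parallel} leaf segment on the same edges. Each of its points has moved by $u$, and each rung length has changed by a factor between $1-u/c$ and $1+u/c$.

\section{Leaves follow shortest paths}\label{s-shadow}

A short path that stays away from the marks crosses the same edges as a leaf, whatever the angle at which it crosses them.

\begin{lemma}\label{shadow}
Let $\sigma$ be a shortest path of length at most $L$ between two edge points, and let $p_0,\dots,p_k$ be the ends of its successive segments. Assume that $p_0$ is interior to an edge and that $\sigma$ does not start along this edge. Start a leaf at $y_0=p_0$ into the same triangle as $\sigma$. Suppose $j\le k$ and that $y_0,\dots,y_{j-1}$ have clearance greater than $2L$. Then $y_0,\dots,y_j$ is a simple leaf segment of length at most $2L$. For each $i\le j$, the points $y_i$ and $p_i$ are interior to the same edge and $|y_i-p_i|\le L$.
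\end{lemma}

\begin{proof}
Let $L_i$ be the length of $\sigma$ up to $p_i$. We prove by induction that $y_i,p_i$ are interior to the same edge and that $|y_i-p_i|\le L_i$. We also show that, if $i<k$, the leaf and $\sigma$ leave this edge into the same triangle.

Suppose this holds for some $i<j$, and call the triangle $T$. The rung from $y_i$ belongs to a corner $v$ of $T$ and has $2L<t<\tau_v-2L$. Put $a=|p_i-v|$, so that $|a-t|\le L_i$. By (\ref{opposite}), the distance from $p_i$ to the side opposite $v$ is at least $\tau_v-a>L$. Thus $p_{i+1}$ lies on the other side through $v$, as $y_{i+1}$ does. If $b=|p_{i+1}-v|$, then
$$|y_{i+1}-p_{i+1}|=|t-b|\le|t-a|+|a-b|\le L_{i+1}.$$
In particular $t/2<b<\tau_v$, so $p_{i+1}$ is interior to its edge. Since $\sigma\cap T$ is a single segment, $\sigma$ either ends there or continues across the other triangle on that edge. This completes the induction.

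Since $a,b>t/2$, equation (\ref{cosine}) gives
$$\lambda(t)\le2\sqrt{\lambda(a)\lambda(b)}\le2|p_i-p_{i+1}|,$$
and summing gives the length bound. Finally, if two of $p_0,\dots,p_j$ were on the same edge, then $\sigma$ would run along that edge between them, which it does not.
\end{proof}

To \emph{unfold} a leaf segment, we lay its triangles in the plane one after another, with consecutive triangles on opposite sides of their common edge. Overlaps do not matter. The next lemma says when a distance measured in the unfolding is the length of a path in $S$.

\begin{lemma}\label{unfold}
Let $y_0,\dots,y_k$, $k\ge1$, be a leaf segment on edges $e_0,\dots,e_k$, of length at most $R/20$. Suppose each $y_i$ is at distance at least $R/4$ from both ends of $e_i$. Let $g\in e_k$ satisfy $|g-y_k|\le R/20$. Then the Euclidean distance from $y_0$ to $g$ in the unfolding equals the least length of a polygonal path $y_0=g_0,g_1,\dots,g_k=g$ with $g_i\in e_i$.
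\end{lemma}

\begin{proof}
Take such a path of least length. Comparison with $y_0,\dots,y_{k-1},g$ shows that its length is at most $R/10$. Since $y_i$ and $y_{i+1}$ are equally far from the common vertex of $e_i$ and $e_{i+1}$, we have
$$|g_{i+1}-y_{i+1}|\le|g_i-y_i|+|g_{i+1}-g_i|.$$
Hence $|g_i-y_i|\le R/10$, and every $g_i$ is interior to $e_i$. If the unfolded path had a bend at $g_i$, we could shorten it by sliding $g_i$ along $e_i$. So it is straight.
\end{proof}

\section{Following a leaf quickly}\label{s-fast}

Put $K=\lceil4\ln(14n)\rceil$. Given a set of edges $E_i$, let $X_i$ be the set of darts on these edges. It is a disjoint union of at most $6n$ open intervals. The following lemma is the source of the near-linear running time.

\begin{lemma}\label{levels}
In time $O(n\log^4n)$ we can compute sets of edges $E_0\supset E_1\supset\dots\supset E_H=\emptyset$, where $E_0$ contains all the edges and $H=O(\log n)$. For each $i<H$ we also compute a set $B_i\subset X_i$ of at most $3n$ darts and a partially defined map $F_i:X_i\to X_i$, with the following properties.
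\begin{enumerate}
\item Where it is defined, $F_i(y)$ is the next dart of $X_i$ on the leaf from $y$. The domain of $F_i$ is a union of components of $X_i\setminus B_i$, called bands. All leaves from one band cross the same sequence of edges until they return to $X_i$.
\item The leaf from a dart of $B_i$ stops at a tangent point without having returned to $X_i$.
\item $F_i$ is defined at each dart of $X_i$ in a simple leaf segment, except possibly the last such dart.
\item A simple leaf segment with $K$ darts in $X_i$ has a dart in $X_{i+1}$.
\end{enumerate}
In time $O(\log n)$ we can find the band containing a dart $y$, the dart $F_i(y)$, the length of the leaf between them, and the relative position of their edges in its unfolding.
\end{lemma}

\begin{proof}
There are at most $9n$ bands for each $i$. On a band, $F_i$ is an isometry, the length of the leaf is an affine function of the starting point, and the unfolding does not depend on the starting point. These data take $O(1)$ numbers per band and can be composed in $O(1)$ steps. We keep the bands and their images sorted. Since $F$ is injective, so is $F_i$, and both $F_i$ and $F_i^{-1}$ can be evaluated by binary search.

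Start with $F_0=F$, and let $B_0$ consist of the $3n$ darts that point into a triangle at one of its tangent points. Then (1)--(3) hold for $i=0$. Assume they hold for $i$.

We first choose $E_{i+1}$. Cut $X_i$ at the points $F_i^{-j}(b)$, for $b\in B_i$ and $0\le j\le K-2$. This gives at most $9nK$ intervals. On each of them the list of edges containing
$$y,\ F_i(y),\ \dots,\ F_i^{K-1}(y)$$
is either constant or undefined, and it is undefined at the cut points. Compute these lists by following the midpoints, and keep those that consist of $K$ distinct edges. This takes time $O(nK^2\log n)$.

Let $m=|E_i|$. If $m<K$, there are no lists, and we put $E_{i+1}=\emptyset$. Otherwise we repeatedly add to $E_{i+1}$ the edge that occurs in the most lists not yet hit. Each choice hits a fraction at least $K/m$ of these lists. After $\lceil m/2\rceil$ choices, at most $9nKe^{-K/2}<1$ lists remain. Thus every list is hit and $|E_{i+1}|\le\lceil m/2\rceil$, which gives $H=O(\log n)$. With a priority queue, the selection also takes time $O(nK^2\log n)$. By (3), any $K$ successive darts of $X_i$ in a simple leaf segment give one of the lists. This proves (4).

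Next, let $F_{i+1}(y)=F_i^j(y)$, where $j\ge1$ is least with $F_i^j(y)\in X_{i+1}$, provided that $j\le K$. Otherwise leave $F_{i+1}(y)$ undefined. For each $b\in B_i$, put into $B_{i+1}$ the first of
$$b,\ F_i^{-1}(b),\ \dots,\ F_i^{-(K-1)}(b)$$
that lies in $X_{i+1}$, if there is one. Then $|B_{i+1}|\le|B_i|$, and (2) is inherited.

Let $I$ be a component of $X_{i+1}\setminus B_{i+1}$. By construction $I$ misses $B_i$. So do its images $F_i^j(I)$, $j<K$, as long as they have not returned to $X_{i+1}$. Each of these intervals therefore lies in a single band or outside the domain of $F_i$. This proves (1) for $i+1$, and we compute the data for $I$ by following its midpoint. We also record the list of at most $K$ bands through which it passes.

Finally, by (4), two successive darts of $X_{i+1}$ in a simple leaf segment have at most $K-1$ darts of $X_i$ between them. This gives (3) for $i+1$. Each of the $H$ stages takes time $O(n\log^3n)$.
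\end{proof}

We call one application of some $F_i$ a \emph{jump}. Jumps away from the marks are well inside their bands:

\begin{lemma}\label{margin}
Suppose $F_i(y)$ is defined, and all points of the leaf from $y$ up to $F_i(y)$ have clearance at least $c$. Then $y$ is at distance at least $c$ from both ends of its band.
\end{lemma}

\begin{proof}
Each dart at distance less than $c$ from $y$ starts a parallel leaf segment, which returns to $X_i$. By Lemma \ref{levels}(2), no such dart is in $B_i$.
\end{proof}

The \emph{level} of an edge, or of a dart on it, is the largest $i$ such that the edge is in $E_i$. A dart of a leaf segment is a \emph{record} if no earlier dart of the segment has a higher level. The \emph{ascent} from a dart is the sequence obtained by repeatedly applying $F_i$, where $i$ is the level of the current dart.

\begin{lemma}\label{search}
Let $y_0,\dots,y_k$ be a simple leaf segment.
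\begin{enumerate}
\item It has at most $KH$ records, and the ascent from $y_0$ visits them in order.
\item Suppose that $y_k$ is the last dart on the leaf from $y_0$ that is reached within length $\Lambda$. Given $y_0$ and $\Lambda$, we can find $y_k$ in time $O(\log^3n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The records of level $i$ come before every dart of higher level, so there are fewer than $K$ of them by Lemma \ref{levels}(4). The record after one of level $i$ is the next dart of $X_i$, and $F_i$ finds it by Lemma \ref{levels}(3). This proves (1).

For (2), call a jump allowed if it is defined and keeps the total length at most $\Lambda$. Follow the ascent while its jumps are allowed. It stops at the last dart of the segment that has the maximum level, say $i_0$. Then, for $i=i_0-1,\dots,0$ in turn, apply $F_i$ while this is allowed. After stage $i$ we are at the last dart of the segment in $X_i$, so we finish at $y_k$. The darts visited on the way down are records of the reversed segment. Hence we try at most $2KH+H+1$ jumps in all.
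\end{proof}

When we run this search we do not know whether the segment is simple. We abandon the search if it tries more than $2KH+H+1$ jumps.

\section{Covering the edges by stations}\label{s-stations}

Let $\eta=\epsilon/C_0$, where $C_0\ge10^5$ is an absolute constant to be fixed in Section \ref{s-proof}. Put
$$\delta=\frac{\eta h}{n^2\Phi^2},\qquad r(z)=\max(\rho(z),\delta).$$
The \emph{scales} are the numbers $R=2^j\delta\le D$, $j\ge0$. There are $O(J)$ of them. Choose an initial vertex on each edge. The \emph{$R$-grid} consists of the interior points of the edges whose distance from the initial vertex is a multiple of $\eta R$. The grid of any scale contains the grids of all larger scales. A point can be rounded to a grid by binary search in $O(J)$ steps.

A \emph{seed} of scale $R$ is a point of the $R$-grid with clearance at most $5R$. For each seed, each of its two darts, and each multiple $\Lambda$ of $\eta R$ in $[0,6R]$, run the search of Lemma \ref{search}(2). If it returns a dart $y$, declare the points of $y$ and of $F(y)$, if defined, to be \emph{stations} of scale $R$. Taking $\Lambda=0$ shows that every seed is a station.

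There are $O(n/\eta)$ seeds and $O(n/\eta^2)$ stations of each scale. Stations and marks together are called \emph{terminals}. The next lemma says that the terminals are dense along the edges. Moreover, if an adjacent triangle is thick at a given point, we can find a terminal without leaving that point's edge.

\begin{lemma}\label{stations}
To each edge point $q$ we can assign a terminal $x(q)$ as follows.
\begin{enumerate}
\item If $\rho(q)<\delta$, then $x(q)$ is a mark on the edge of $q$ and $|q-x(q)|\le\Phi\delta$. If $q$ is a mark, then $x(q)=q$.
\item If $R\le\rho(q)<2R$ for a scale $R$, then $x(q)$ is a station of scale $R$ and $d(q,x(q))\le2\eta R$. If, in addition, $q$ is an end of a rung of length at least $2\eta R$, then $x(q)$ is on the edge of $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Lemma \ref{own}. In (2), if $q$ has clearance at most $4R$, take $x(q)$ to be a seed within $\eta R$ of $q$ on its edge.

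Otherwise, a shortest path from $q$ to a nearest mark has length less than $2R$ and does not start along an edge. Apply Lemma \ref{shadow} to it with $L=2R$. The leaf $y_0=q,y_1,\dots$ follows this path as long as its clearance exceeds $4R$. If it follows the path to the end, it arrives within $2R$ of a mark on the same edge. So there is a first $j\ge1$ for which $y_j$ has clearance at most $4R$. The segment $y_0,\dots,y_j$ is simple and has length at most $4R$.

The last rung has $4R<t<\tau_v-4R$, so there is a seed within $\eta R$ of $y_j$ on its edge. The parallel leaf segment through this seed, read backwards, is simple and has length $Y\le5R$. It ends at a point $q'$ on the edge of $q$ with $|q-q'|\le\eta R$.

Let $\Lambda$ be the largest multiple of $\eta R$ that is less than $Y$. The search from this seed with length $\Lambda$ succeeds, and returns a dart $y$ that comes before $q'$. The station $F(y)$ is reached at a length in $(\Lambda,Y]$. It is therefore within $\eta R$ of $q'$ and within $2\eta R$ of $q$.

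Now suppose a rung at $q$ has length at least $2\eta R$. Then the parallel rung at $q'$ has length at least $\eta R$. If this is the rung by which our leaf arrives at $q'$, then $F(y)=q'$. If it is the rung by which the leaf leaves $q'$, then the search with length $\Lambda+\eta R$ returns $q'$. In both cases $q'$ is a station, and we take $x(q)=q'$.
\end{proof}

The assignment $q\mapsto x(q)$ is used only in the analysis. The algorithm never computes $\rho$.

\section{Crossing the thin parts}\label{s-links}

The graph $G$ has two kinds of arcs. First, for each triangle we include a planar $(1+\eta)$-spanner of the terminals on its boundary. Its arcs lie in the triangle, by convexity, and are weighted by their lengths. Thus
\begin{equation}\label{face}
d_G(x,x')\le(1+\eta)|x-x'|
\end{equation}
for terminals $x,x'$ of the same triangle.

The arcs of the second kind are called \emph{links}. For each station $x$ of scale $R$ and each of its two darts, follow the ascent for at most $KH$ jumps. Stop before a jump if
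\begin{itemize}
\item it is undefined, or
\item it would make the total length exceed $R/20$, or
\item the current dart is at distance less than $R/4$ from an end of its band.
\end{itemize}
For each point $y$ reached, including $x$ itself, join $x$ to every point $g$ of the $R$-grid that lies on the edge of $y$ and satisfies $|g-y|\le R/20$. The weight is the distance from $x$ to $g$ in the unfolding. The points $g$ are new nodes of $G$, and copies of the same point are identified, even if they come from different scales.

Because of the third stopping rule, every point of the leaf that we jump over or reach is at distance at least $R/4$ from the ends of its edge. Lemma \ref{unfold} then shows that the weight of a link is the length of a path in $S$. This is also clear for links along the edge of $x$. Hence $d\le d_G$.

\begin{lemma}\label{short}
Let $q,q'$ be edge points with $d(q,q')\le r(q)/500$, and put $x=x(q)$, $x'=x(q')$.
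\begin{enumerate}
\item If $\rho(q)\ge\delta$ and $\rho(q')\ge\delta$, then $d_G(x,x')\le d(q,q')+O(\eta\,r(q))$.
\item Otherwise $d_G(x,x')=O(\eta h/n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $R$ and $R'$ be the scales of $x$ and $x'$. Then $R/2\le R'\le2R$. Let $\sigma$ be a shortest path from $x$ to $x'$. Its length $L$ satisfies
$$L\le d(q,q')+6\eta R\le R/100\le\min(R,R')/50 .$$
If $x$ and $x'$ are on the same edge, we are done by (\ref{face}). Suppose they are not. Every point within $2L$ of $x$ has
$$\rho\ge(1-2\eta)R-2L>R/2>2L .$$
In particular $\sigma$ contains no vertex, so it does not run along any edge.

Let $p_0,\dots,p_k$ be the ends of the segments of $\sigma$. Apply Lemma \ref{shadow} for $j=1,\dots,k$ in turn. At each step the leaf built so far is within $2L$ of $x$, so the clearance hypothesis holds for the next step. We obtain a simple leaf segment $x=y_0,\dots,y_k$ on the same edges $e_0,\dots,e_k$ as $\sigma$. Its length is at most $R/25$, and all its points have clearance at least $R/2$. The same argument applies from $x'$, with $R'$ in place of $R$ and the edges in reverse order.

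Choose an edge $e_i$ of maximum level among $e_0,\dots,e_k$. It gives a record of both leaf segments. By Lemmas \ref{margin} and \ref{search}(1), the ascents from $x$ and from $x'$ both reach $e_i$ before any stopping rule applies.

Choose $g\in e_i$ in the coarser of the two grids, with $|g-p_i|\le2\eta R$. It is within $L+2\eta R\le\min(R,R')/20$ of the points where the two leaves meet $e_i$. So $G$ has links from both $x$ and $x'$ to $g$. Compare each link with the corresponding part of $\sigma$, with $p_i$ moved to $g$. By Lemma \ref{unfold}, the two weights add up to at most $L+4\eta R$. Thus $d_G(x,x')\le d(q,q')+10\eta R$.

(2) In this case $r(q),r(q')\le2\delta$. By Lemma \ref{stations}, both $\rho(x)$ and $d(x,x')$ are $O(\Phi\delta)$. So $\rho=O(\Phi\delta)$ along a shortest path from $x$ to $x'$. This path has at most $n$ segments. By Lemma \ref{own}, we can move each point where two segments meet to a mark on the same edge, at distance $O(\Phi^2\delta)$. Vertices are left where they are. Consecutive points of the new path are terminals of a common triangle. Hence (\ref{face}) gives $d_G(x,x')=O(n\Phi^2\delta)=O(\eta h/n)$.
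\end{proof}

\section{The graph approximates all distances}\label{s-proof}

We can now prove Theorem \ref{spanner}. Let $\gamma$ be a shortest path between distinct vertices $u,w$, and let $\ell\ge h$ be its length. Starting at $u$, cut $\gamma$ into arcs. The arc that begins at $z$ has length $r(z)/1000$, except that the last one may be shorter. List, in order along $\gamma$, the ends of all these arcs together with the first and last edge point of each arc that has any. Since $r$ is $1$-Lipschitz and $r(w)=\delta\le\ell$, the listed points satisfy
\begin{equation}\label{sum}
\sum_z r(z)=O(\ell).
\end{equation}

Only $O(n)$ listed points have $\rho<3\delta$. Indeed, an arc containing such a point lies within $4\delta$ of a single mark. As $\gamma$ is a shortest path, it spends length at most $8\delta$ within $4\delta$ of any one mark. Every arc but the last has length at least $\delta/1000$, and there are at most $6n$ marks.

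Call a listed point $z$ \emph{deep} if it is interior to a triangle $T$ and its distance from $\partial T$ is greater than $4\eta r(z)$. Both neighbors of a deep point in the list lie in the same closed triangle $T$, because we listed the first and last edge points of each arc. If $z$ is not deep, let $q(z)$ be a nearest point on the boundary of its triangle. Then $|z-q(z)|\le4\eta r(z)$, and $q(z)=z$ if $z$ is an edge point.

Let $z,z'$ be consecutive among the listed points that are not deep, and write $q=q(z)$, $q'=q(z')$. We claim that
\begin{equation}\label{step}
d_G(x(q),x(q'))\le(1+\eta)\,d(z,z')+O\big(\eta r(z)+\eta r(z')\big)+\beta,
\end{equation}
where $\beta=O(\eta h/n)$, and $\beta=0$ unless $\rho(z)<3\delta$ or $\rho(z')<3\delta$.

{\bf Case 1:} There is no deep point between $z$ and $z'$. Then they lie on one arc, so $d(z,z')\le r(z)/990$. Since $\eta\le10^{-5}$, this gives $d(q,q')\le r(q)/500$. Now (\ref{step}) follows from Lemma \ref{short}.

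{\bf Case 2:} There are deep points between $z$ and $z'$. These points, together with $z$ and $z'$, lie in one triangle $T$, and $q,q'\in\partial T$. We show that $x(q)\in\partial T$.

If $\rho(q)<\delta$, this is Lemma \ref{stations}(1). Otherwise $q$ is not a mark, so it is an end of a rung in $T$. Let this rung belong to the corner $v$, of angle $\theta$, and put $t=|q-v|\ge\rho(q)=r(q)$. The deep point $z^*$ next to $z$ is within $r(q)/500$ of $q$, so $|z^*-v|\le2t$. The disk of radius $4\eta r(z^*)$ about $z^*$ lies inside the angle at $v$. Therefore
$$\lambda(t)=2t\sin(\theta/2)\ge|z^*-v|\sin(\theta/2)\ge4\eta r(z^*)\ge2\eta\rho(q).$$
By Lemma \ref{stations}(2), $x(q)$ is on the edge of $q$.

In the same way $x(q')\in\partial T$. Now (\ref{step}) follows from (\ref{face}), the distance bounds in Lemma \ref{stations}, and $\Phi\delta\le\eta h/n$.

The points $u,w$ are not deep, and $x(u)=u$, $x(w)=w$. Summing (\ref{step}) and using (\ref{sum}), we get
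$$d_G(u,w)\le(1+\eta)\ell+O(\eta\ell)+O(n)\cdot O(\eta h/n)=(1+O(\eta))\,\ell .$$
All the constants are absolute, so this is at most $(1+\epsilon)\ell$ if $C_0$ is large enough.

It remains to count the work. The structure of Lemma \ref{levels} takes time $O(n\log^4n)$. There are $O(\eta^{-2}nJ)$ stations, and finding them takes $O(\log^3n)$ time per search. Each station lies in at most two triangles, so the planar spanners have $O(\eta^{-3}nJ)$ arcs in all, and take time $O(\eta^{-3}nJ^2)$. Each station reaches $O(\log^2n)$ edges and has $O(1/\eta)$ links to each. This gives $O(\eta^{-3}nJ\log^2n)$ links. Finding their grid points, and identifying equal ones by sorting, costs $O(J)$ per link. Since $\log n=O(J)$, the total is $O(\epsilon^{-3}nJ^2\log^2n)$. This proves Theorem \ref{spanner}.

\section{Recovering a path}\label{s-path}

Dijkstra's algorithm finds a shortest path in $G$ within the time bound of Theorem \ref{spanner}. The corresponding path in $S$ may cross the same edges many times, so we cannot afford to write it out. We remove the repetitions first.

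\begin{lemma}\label{path}
Given vertices $u,w$, we can compute, within the time bound of Theorem \ref{spanner}, a path in $S$ from $u$ to $w$ with at most $n$ segments and length at most $d_G(u,w)$.
\end{lemma}

\begin{proof}
A shortest path in $G$ represents a polygonal path $\gamma$ in $S$ of the same length. Let $W$ be the word that lists a containing triangle for each of its successive segments. A spanner arc, or a link along an edge, contributes one letter. Any other link contributes the words of at most $KH$ bands, or the reverse of this. The word of a band of $F_{i+1}$ is the concatenation of at most $K$ words of bands of $F_i$, and these lists were recorded in Lemma \ref{levels}. We regard a reversed band as a separate symbol.

Every arc of $G$ has a terminal as an end, so the path has $O(\eta^{-2}nJ)$ arcs. Thus $W$ has a compressed description of size $O(\eta^{-2}nJ\log^2n)$. We can also tabulate the first letter of the word of each symbol.

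Read this description from right to left, expanding each symbol only the first time it is met. Keep track of the first letter of the part of $W$ already passed. The last occurrence of a triangle in $W$ is never skipped, because every triangle in a skipped symbol occurs again further to the right. So, in time linear in the size of the description, we find for each triangle the letter that follows its last occurrence.

Let $T_1$ be the first letter of $W$, and let $T_{j+1}$ be the letter after the last occurrence of $T_j$, until $W$ ends. These triangles are distinct. Replace the part of $\gamma$ from the chosen entry into $T_j$ to its last exit from $T_j$ by a straight segment. This does not increase the length, and gives a path through $T_1,T_2,\dots$ in order. Hence the shortest path through this chain has length at most $d_G(u,w)$. To compute it, split the chain wherever two consecutive triangles share only a vertex, and apply the linear time algorithm of \cite{LP,HS} to each piece.
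\end{proof}

\section{Removing the dependence on the geometry}\label{s-geometry}

We now prove Theorem \ref{main} by reducing it to a surface with $\Phi=O(n^2/\epsilon)$. We may assume that $s\ne t$. After subdividing $O(1)$ triangles, we may also assume that $s$ and $t$ are vertices.

First we estimate $d(s,t)$ within a factor $O(n)$, by a standard bottleneck argument (compare \cite{VA}). Form a graph whose nodes are the vertices, edges and triangles of $S$, with two nodes adjacent if one is a face of the other. Give each node a weight equal to its distance from $s$ in $\reals^3$. Let $L$ be the least possible maximum weight along a chain from $s$ to $t$. It can be computed in time $O(n\log n)$, and $L\ge|s-t|>0$.

A shortest path stays within Euclidean distance $d(s,t)$ of $s$, so $L\le d(s,t)$. Conversely, an optimal chain without repetitions has at most $7n$ nodes, and each contains a point within $L$ of $s$. Consecutive points lie in a common triangle and are at most $2L$ apart. Thus
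$$L\le d(s,t)\le14nL .$$

Next we discard the large scales. Intersect $S$ with the cube of side $30nL$ centered at $s$. Each triangle becomes a convex polygon with at most nine sides. Discard the polygons of zero area, triangulate the others by diagonals, and keep the component containing $s$. The result $S_1\subset S$ is a polyhedral surface with at most $7n$ triangles and with edges of length $O(nL)$. It contains every shortest path from $s$ to $t$, since these paths lie in the interior of the cube.

Finally we remove the small scales, by a device similar to the mollification of edge lengths in \cite{SC}. Put $\kappa=\epsilon L/(30n)$. Let $N$ be the number of vertices of $S_1$, and index the standard basis $\{\mathbf e_v\}$ of $\reals^N$ by these vertices. Send each vertex $v$ to $(v,\kappa\mathbf e_v)\in\reals^{3+N}$, and extend affinely over the triangles. The image $S_2$ is a polyhedral surface. We never write down its coordinates: an edge of length $a$ simply gets the new length $(a^2+2\kappa^2)^{1/2}$.

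The coordinate belonging to $v$ equals $\kappa$ at $v$ and vanishes on the line through any opposite side. So every altitude of $S_2$ is at least $\kappa$, and $S_2$ has $\Phi=O(n^2/\epsilon)$.

The projection from $S_2$ to $S_1$ does not increase lengths. In the other direction, lifting adds at most $\sqrt2\,\kappa$ to the length of a segment in a triangle. A shortest path in $S_1$ has at most $7n$ segments, so
$$d_{S_2}(s,t)\le d(s,t)+7\sqrt2\,n\kappa\le(1+\epsilon/3)\,d(s,t).$$

Apply Theorem \ref{spanner} and Lemma \ref{path} to $S_2$, with $\epsilon/3$ in place of $\epsilon$, and project the resulting path to $S_1\subset S$ using barycentric coordinates. Its length is at most
$$(1+\epsilon/3)^2\,d(s,t)\le(1+\epsilon)\,d(s,t).$$
Since $J=O(\log(n/\epsilon))$ for $S_2$, the total time is $O(\epsilon^{-3}n\log^4(n/\epsilon))$. This proves Theorem \ref{main}.

\end{document}
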